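\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\R}{\mathbb R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\vL}{\vec L}
\newcommand{\vR}{\vec R}
\newcommand{\hg}{\widehat g}

\title{Constant Q-curvature of higher order on conformally Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Einstein metrics have constant Q-curvature. We prove the converse within
the conformal class of a closed Riemannian Einstein $n$-manifold of
non-negative scalar curvature: for $1\le k\le n/2+1$, a metric in the
class has constant Q-curvature of order $2k$ if and only if it is
Einstein. This includes Branson's critical Q-curvature in every even
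dimension. It extends theorems of Obata, V\'etois and Lin--Wu for the
orders two, four and six. The proof rests on a sharp contraction property
of the inverse GJMS operator, which needs only a lower Ricci bound and
also holds at fractional orders. The bound on $k$ is optimal in all even
dimensions and all large odd dimensions. For negative Einstein metrics
the converse is shown to hold for odd $k<n/2$ and to fail for $k=n/2$.
\end{abstract}

\maketitle

\section{Introduction}

The GJMS operators $P_k$ \cite{GJMS} are conformally covariant operators
with leading term $(-\Delta)^k$. The first two are the conformal
Laplacian and the Paneitz operator. With each is associated a curvature
$Q_k$ of order $2k$ \cite{Br}. The curvature $Q_1$ is a multiple of the
scalar curvature, and in even dimension $n$ the curvature $Q_{n/2}$ is
Branson's critical Q-curvature. Gover \cite{Go} (see also \cite{FG})
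proved that if $\Ric^g=(n-1)\lambda g$ then
\begin{equation}\label{product}
P_k^g=\prod_{j=1}^k(-\Delta+c_j\lambda),\qquad
Q_k^g=\frac{\Gamma(n/2+k)}{\Gamma(n/2-k+1)}\,\lambda^k,
\end{equation}
where $c_j=(n/2+j-1)(n/2-j)$. (Our signs differ from his by $(-1)^k$.)
He also showed that the product defines a conformally covariant operator
which is independent of the Einstein metric chosen in the conformal
class. This holds even when $n$ is even and $k>n/2$. So on a conformally
Einstein manifold $Q_k$ is defined for all $k$, with $P_k1=(n/2-k)Q_k$.

In particular every $Q_k$ is constant for an Einstein metric. Our main
result is that this property characterises the Einstein metrics in the
conformal class. Manifolds are connected and Riemannian throughout.

\begin{theorem}\label{main}
Let $(M,g)$ be a closed Einstein manifold of dimension $n\ge3$ with
non-negative scalar curvature, and let $k$ be an integer with
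$1\le k\le n/2+1$. A metric $\hg$ conformal to $g$ has constant $Q_k$ if
and only if it is Einstein. In that case $\hg$ is a constant multiple of
$g$, unless $(M,g)$ is a round sphere.
\end{theorem}

The case $k=1$ is Obata's theorem \cite{Ob71}. The case $k=2$ is due to
V\'etois \cite{Ve}, whose argument was simplified and extended by Case
\cite{Ca} and Li--Wei \cite{LiWei}. The extension to higher orders is
listed as an open problem by Case and Gover \cite[Section 4.2]{CG}, and
Lin and Wu \cite{LW} recently settled $k=3$, $n\ge6$. These proofs use
integral identities, constructed separately for each order. On the round
sphere the classification at higher orders is known by the methods of
moving planes and moving spheres \cite{CY,Lin,WX,CLO,Li}, which depend on
the symmetries of the sphere.

We deduce Theorem \ref{main} from an estimate that treats all orders
together and does not need the Einstein equation. Let $(M,g)$ be closed,
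of dimension $n\ge2$, with $\Ric\ge(n-1)g$. Take a complete orthogonal
system of eigenfunctions
$$
-\Delta\phi_i=\ell_i(\ell_i+n-1)\phi_i,\qquad \phi_0=1,\quad \ell_i\ge0 .
$$
By Lichnerowicz's estimate, $\ell_i\ge1$ for $i\ge1$. For real $\gamma>0$
put
\begin{equation}\label{Pgamma}
a=\frac n2-\gamma,\quad s=\frac n2+\gamma,\quad
q=\frac{\Gamma(s)}{\Gamma(a+1)},\quad
P_\gamma\phi_i=\frac{\Gamma(\ell_i+s)}{\Gamma(\ell_i+a)}\,\phi_i .
\end{equation}
On the sphere this is the spectral formula for the fractional GJMS
operator \cite{Br}. For an integer $\gamma=k$ it is the product
\eqref{product} with $\lambda=1$. Note that $P_\gamma1=aq$. We write
$$
\Lambda(t)=\frac{t^{-a}-1}{a}\quad(a\ne0),\qquad
\Lambda(t)=-\log t\quad(a=0).
$$
With $\gamma=k$, the critical and non-critical transformation laws for
$\hg=v^{-2}g$ then both read
\begin{equation}\label{law}
P_k^g\Lambda(v)+Q_k^g=Q_k^{\hg}\,v^{-s}.
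\end{equation}
Let $\theta(x,y)$ be the distance on $M$, which is at most $\pi$ by
Myers' theorem. For a smooth positive function $v$ set
$$
K(v)=\sup_{x\ne y}
\frac{\sinh\big(\frac12|\log v(x)-\log v(y)|\big)}
{\sin\big(\frac12\theta(x,y)\big)} .
$$
This number is finite, and is unchanged when $v$ is multiplied by a
positive constant.

\begin{theorem}\label{contraction}
Let $(M,g)$ be a closed manifold of dimension $n\ge2$ with
$\Ric\ge(n-1)g$, and let $0<\gamma<n/2+1$. If smooth positive functions
$v,w$ satisfy
\begin{equation}\label{vw}
P_\gamma\Lambda(v)+q=w^{-s},
\end{equation}
then $K(v)\le K(w)$. If equality holds, then either $w$ is constant, or
$(M,g)$ is the unit sphere in $\R^{n+1}$ and $w$ is the restriction of an
affine function.
\end{theorem}

When the Q-curvature is constant, $w$ is a multiple of $v$ and equality
is forced. The same estimate gives a Liouville theorem, which covers the
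fractional Yamabe equation for \eqref{Pgamma}.

\begin{corollary}\label{liouville}
Let $(M,g)$ be as in Theorem \ref{contraction}, let $0<\gamma<n/2$, and
let $1<p\le\frac{n+2\gamma}{n-2\gamma}$. Every smooth positive solution
of $P_\gamma u=u^p$ is constant, unless $p=\frac{n+2\gamma}{n-2\gamma}$,
$(M,g)$ is the unit sphere, and $u^{-1/a}$ is affine.
\end{corollary}

The strategy is as follows. A bound on $K(w)$ allows us to extend
$w^{-s}$ to a function $F$ on the unit ball of the metric cone over $M$,
with $|dF|\le\beta(r\partial_r+s)F$. We construct an extension $U$ of
$\Lambda(v)$ such that $dU$ and $(r\partial_r+a)U+1$ are obtained from
$dF$ and $(r\partial_r+s)F$ by applying one and the same function of a
Laplacian. That function is the reciprocal of the multiplier
\eqref{Pgamma} in dimension $n+2$. It is a positive average of heat
operators, so the inequality passes from $F$ to $U$.

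Several ingredients are classical. On the sphere, a bound on $K$ is a
family of the reflection inequalities used in the method of moving
spheres \cite{Li}. Two-point estimates under a Ricci bound are familiar
from \cite{AC}. Commuting a gradient with a heat semigroup is the method
of Bakry and \'Emery \cite{BE}, and the domination of semigroups that we
use goes back to \cite{HSU}. Our extension is a version of McShane's
\cite{Mc}, carried out in the ambient space of \cite{FG,GJMS}.

Section \ref{cone} sets up the geometry and analysis on the cone. In
Section \ref{operators} we construct $U$ and prove the results above.
Section \ref{beyond} treats higher orders and negative scalar curvature.

\section{The metric cone and the ambient space}\label{cone}

In this section and the next, until the proof of Theorem \ref{main}, we
assume the hypotheses of Theorem \ref{contraction} on $(M,g)$ and
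$\gamma$. Thus $a>-1$, $q>0$ and $a+s=n$.

Give $(0,\infty)\times M$ the metric $g_C=dr^2+r^2g$, write its points as
$\xi=rx$, and add the vertex $r=0$. The distance is given by
$$
d_C(rx,r'y)^2=r^2+r'^2-2rr'\cos\theta(x,y).
$$
The Euler field $E=r\partial_r$ satisfies $\nabla E=\mathrm{Id}$. The
Ricci tensor $\Ric_C$ is the pull-back of $\Ric^g-(n-1)g$, so it is
non-negative and has norm $O(r^{-2})$. Put $B=(0,1)\times M$, let
$\overline B$ be its closure, and identify $M$ with $\{r=1\}$.

\subsection{Monotone extensions}

Let $\Omega=\{(\tau,\xi):\tau>0,\ r(\xi)\le\tau\}$ and
$\cQ=\{(\rho,\rho x):\rho>0,\ x\in M\}$. When $\Ric=(n-1)g$, the metric
$-d\tau^2+g_C$ is the ambient metric and $\cQ$ is its null cone. For
$0<\beta<1$ define a dilation invariant partial order on $\Omega$ by
$$
(\tau,\xi)\preceq(\tau',\xi')\iff \tau'-\tau\ge\beta\,d_C(\xi,\xi'),
$$
and put $\kappa(\beta)=\beta/\sqrt{1-\beta^2}$. With
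$\theta=\theta(x,y)$ we have
$d_C(y,\rho x)^2=(\rho-1)^2+4\rho\sin^2(\theta/2)$. Therefore
\begin{equation}\label{order}
(1,y)\preceq(\rho,\rho x)\iff
\sinh\big(\tfrac12\log\rho\big)\ge\kappa(\beta)\sin(\theta/2).
\end{equation}
It follows that $K(w)\le\kappa(\beta)$ exactly when the function
$\tilde w(\rho,\rho x)=\rho\,w(x)$ is non-decreasing on $\cQ$.

\begin{lemma}\label{extend}
If $K(w)\le\kappa(\beta)$, then $w$ extends to a positive Lipschitz
function $W$ on $\overline B$ with $|dW|\le\beta(W-EW)$ almost everywhere.
\end{lemma}

\begin{proof}
For $z\in\Omega$ let
$$
\tilde W(z)=\inf\{\tilde w(z'):z'\in\cQ,\ z\preceq z'\}.
$$
The set is non-empty because $\beta<1$, and $\tilde W\ge\tau\min w$. The
function $\tilde W$ is non-decreasing, is homogeneous of degree one, and
equals $\tilde w$ on $\cQ$. Put $W=\tilde W(1,\cdot)$.

Given $\xi,\xi'\in\overline B$, let
$\rho=1+\frac{\beta}{1-\beta}d_C(\xi,\xi')$. Since
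$d_C(\xi,\rho\xi')\le d_C(\xi,\xi')+\rho-1$, we have
$(1,\xi)\preceq(\rho,\rho\xi')$, and so $W(\xi)\le\rho W(\xi')$. Thus
$\log W$, and hence $W$, is Lipschitz. Suppose $W$ is differentiable at
$\xi\in B$ and $e$ is a unit vector there. Then
$t\mapsto\tilde W(1+\beta t,\exp_\xi te)$ is non-decreasing near $t=0$.
As $\tilde W(\tau,\xi)=\tau W(\xi/\tau)$, this gives
$\beta(W-EW)+dW(e)\ge0$.
\end{proof}

We need the converse in the following form.

\begin{lemma}\label{restrict}
Let $v$ be smooth and positive on $M$, and let $U$ be a locally Lipschitz
function on $(0,1]\times M$ with $U|_M=\Lambda(v)$. If
$|dU|\le\beta\big((E+a)U+1\big)$ almost everywhere, then
$K(v)\le\kappa(\beta)$.
\end{lemma}

\begin{proof}
Put $\tilde U(\tau,\xi)=\tau^{-a}U(\xi/\tau)+\Lambda(\tau)$. Then
$\tilde U(\rho,\rho x)=\Lambda(\rho v(x))$, and
$$
\partial_\tau\tilde U=-\tau^{-a-1}\big((E+a)U+1\big)(\xi/\tau),\qquad
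|d_\xi\tilde U|=\tau^{-a-1}|dU|(\xi/\tau).
$$
So $|d_\xi\tilde U|\le-\beta\,\partial_\tau\tilde U$ almost everywhere.
Consequently $\tilde U$ is non-increasing along every smooth curve in
$\{0<r<\tau\}$ with $\dot\tau>\beta|\dot\xi|$. Indeed, by Fubini's
theorem this holds for almost every small translate of a short arc in a
coordinate chart, and then for the arc itself by continuity.

Suppose $0<\theta(x,y)<\pi$ and $\rho-1>\beta\,d_C(y,\rho x)$. Let
$\xi(t)$, $0\le t\le1$, be the straight segment from $y$ to $\rho x$ in
the flat sector over a minimising geodesic from $y$ to $x$. Let
$\tau(t)=1+t(\rho-1)$. Then $\dot\tau>\beta|\dot\xi|$, and
$0<r(\xi(t))<\tau(t)$ for $0<t<1$. Hence
$\Lambda(\rho v(x))\le\Lambda(v(y))$. As $\Lambda$ is strictly
decreasing, $v(y)\le\rho v(x)$. The result follows from \eqref{order}
and continuity, since such pairs $(x,y)$ are dense in $M\times M$.
\end{proof}

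\subsection{Laplacians on the unit ball}

On functions and $1$-forms on $B$, respectively, consider
\begin{align*}
L&=-\Delta_C+E(E+n+1),\\
\vL&=\nabla^*\nabla+\Ric_C+\nabla_E(\nabla_E+n+1).
\end{align*}
Since $\operatorname{div}E=n+1$, these are symmetric on compactly
supported sections for the volume measure of $g_C$. The quadratic form,
or energy, of $\vL$ is
\begin{equation}\label{energy}
\int_B\big(|\nabla\omega|^2-|\nabla_E\omega|^2+\Ric_C(\omega,\omega)\big),
\end{equation}
and that of $L$ is $\int_B(|d\psi|^2-(E\psi)^2)$. Both are non-negative
because $|E|=r<1$. We use the same symbols $L,\vL$ for the Friedrichs
extensions.

When $M=S^n$, the operator $L$ is well known from the theory of
orthogonal polynomials on the ball \cite{DX}. It is then minus the
Laplacian of $S^{n+2}\subset\R^{n+1}\times\R^2$, acting on functions of
the first factor. Indeed the metric of that sphere is
\begin{equation}\label{join}
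(1-r^2)^{-1}dr^2+r^2g+(1-r^2)\,d\varphi^2,\qquad \varphi\in\R/2\pi\mathbb Z .
\end{equation}

\begin{lemma}\label{heat}
\begin{enumerate}
\item[(i)] A bounded smooth function or $1$-form on $B$ of finite energy
lies in the domain of $L$ or $\vL$, provided that its image under the
differential operator is in $L^2$.
\item[(ii)] The semigroup $e^{-tL}$ preserves positivity, $e^{-tL}1=1$,
and $|e^{-t\vL}\omega|\le e^{-tL}|\omega|$ for $\omega\in L^2$.
\item[(iii)] Let $m$ be a function and $\omega$ a $1$-form in $L^2$. As
$t\to\infty$, $e^{-tL}m$ converges in $L^\infty$ to the mean $\bar m$ of
$m$ over $B$, and $e^{-t\vL}\omega$ converges in $L^\infty$ to the
orthogonal projection $\bar\omega$ of $\omega$ on $\ker\vL$. The form
$\bar\omega$ is parallel.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The integral of $1/((1-r^2)r^n)$ diverges at both ends of $(0,1)$. So
there are $\chi_j\in C_c^\infty(0,1)$ with $0\le\chi_j\le1$,
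$\chi_j\to1$ pointwise, and $\int(1-r^2)(\chi_j')^2r^n\,dr\to0$. If
$\omega$ is bounded and has finite energy, then $\chi_j\omega\to\omega$
in $L^2$ and in energy. Thus $\omega$ is in the form domain. Integration
by parts against compactly supported sections gives the claim.

(ii) The operators are uniformly elliptic on
$B_j=[1/j,1-1/j]\times M$. Let $\omega_t$ solve
$(\partial_t+\vL)\omega_t=0$ on $B_j$ with Dirichlet conditions and
smooth compactly supported initial value. For
$h=(|\omega_t|^2+\epsilon^2)^{1/2}$ we have $|Yh|\le|\nabla_Y\omega_t|$
for every vector $Y$. Using an orthonormal frame containing $\partial_r$
we obtain
\begin{align*}
h(\partial_t+L)h={}&-\Ric_C(\omega_t,\omega_t)
-\big(|\nabla\omega_t|^2-|\nabla_E\omega_t|^2\big)\\
&+\big(|dh|^2-(Eh)^2\big)\ \le\ 0 .
\end{align*}
The maximum principle, followed by $\epsilon\to0$, gives the domination
for the Dirichlet semigroups on $B_j$. The scalar one preserves
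positivity. By monotone convergence of forms, these semigroups converge
strongly to those of the Friedrichs extensions, which therefore have the
same properties. Finally $L1=0$ by (i).

(iii) The convergence holds in $L^2$ by the spectral theorem, and
sections of zero energy are parallel by \eqref{energy}. It remains to
show that $e^{-L}$ is bounded from $L^2$ to $L^\infty$, since by (ii) the
same is then true of $e^{-\vL}$.

Cover $M$ by finitely many smooth closed discs $D$, and identify each
with a closed hemisphere of $S^n$ by a diffeomorphism. On $(0,1)\times D$
the volume measure and the scalar energy density are uniformly comparable
with those defined by the round metric. By \eqref{join}, the latter come
from the volume and Dirichlet energy of $\varphi$-independent functions
on a hemisphere of $S^{n+2}$. Applying the Sobolev inequality of that
hemisphere and summing over the discs gives
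$$
\|\psi\|_{2(n+2)/n}^2\le C\langle(L+1)\psi,\psi\rangle,
\qquad\psi\in C_c^\infty(B).
$$
For a symmetric Markov semigroup, such a Sobolev inequality implies
boundedness from $L^2$ to $L^\infty$ at every positive time
\cite[Section 2.4]{Da}.
\end{proof}

\section{The inverse GJMS operators}\label{operators}

Define a function $\mathfrak r$ on $[0,\infty)$ by
$$
\mathfrak r\big(\nu(\nu+n+1)\big)=\frac{\Gamma(\nu+a+1)}{\Gamma(\nu+s+1)},
\qquad\nu\ge0,
$$
and put $R=\mathfrak r(L)$ and $\vR=\mathfrak r(\vL)$. Since $a>-1$, the
beta integral and the subordination formula give
\begin{align*}
\frac{\Gamma(\nu+a+1)}{\Gamma(\nu+s+1)}
&=\frac1{\Gamma(2\gamma)}\int_0^\infty
e^{-\nu y}e^{-(a+1)y}(1-e^{-y})^{2\gamma-1}\,dy,\\
e^{-\nu y}&=\int_0^\infty\frac{y}{\sqrt{4\pi t^3}}\,
e^{-(y-(n+1)t)^2/4t}\,e^{-t\nu(\nu+n+1)}\,dt .
\end{align*}
Hence there is a strictly positive function $\mu$ on $(0,\infty)$, with
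finite integral $\mathfrak r(0)=1/(sq)$, such that
\begin{equation}\label{average}
R=\int_0^\infty e^{-tL}\mu(t)\,dt,\qquad
\vR=\int_0^\infty e^{-t\vL}\mu(t)\,dt .
\end{equation}
By Lemma \ref{heat} both operators are bounded on $L^2$ and on
$L^\infty$. They are related to $P_\gamma$ as follows.

\begin{proposition}\label{intertwine}
Let $u\in C^\infty(M)$, and let $F$ be a Lipschitz function on
$\overline B$ with $F|_M=P_\gamma u+q$. Then $u$ has a locally Lipschitz
extension $U$ to $(0,1]\times M$ such that, almost everywhere,
\begin{equation}\label{key}
dU=\vR\,dF,\qquad (E+a)U+1=R\,(E+s)F .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: eigenfunctions.} Let $\cP$ be the space of finite linear
combinations of the functions $r^{\ell_i+2j}\phi_i$, for integers
$i,j\ge0$. Put
$$
L_0=-\Delta_C+E(E+n-1).
$$
Since $\Delta_C=r^{-2}(E(E+n-1)+\Delta)$, we have
$(L_0\psi)|_M=-\Delta(\psi|_M)$ and
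$$
L_0(r^\nu\phi_i)=\nu(\nu+n-1)r^\nu\phi_i
-(\nu-\ell_i)(\nu+\ell_i+n-1)r^{\nu-2}\phi_i .
$$
For fixed $i$ this action is triangular with distinct diagonal entries.
So $\cP$ has a basis of functions
$\psi_{ij}=(r^{\ell_i+2j}+\text{lower powers})\phi_i$ with
$$
L_0\psi_{ij}=\nu(\nu+n-1)\psi_{ij},\qquad \nu=\ell_i+2j .
$$
We have $\psi_{i0}|_M=\phi_i$. For $j\ge1$, restricting the last equation
to $M$ shows that $\psi_{ij}|_M=0$. Apart from $\psi_{00}=1$, every basis
element has $\nu\ge1$.

Fix such an element $\psi=\psi_{ij}$, and set
$$
\psi_+=(E+\nu+n-1)\psi,\qquad \psi_-=(E-\nu)\psi .
$$
If $j=0$ then $\psi_-=0$, and otherwise $\nu\ge2$. We claim that
\begin{equation}\label{eigen}
\begin{gathered}
L\psi_+=\nu(\nu+n+1)\psi_+,\qquad L\psi_-=(\nu-2)(\nu+n-1)\psi_-,\\
\vL\,d\psi=(\nu-1)(\nu+n)\,d\psi .
\end{gathered}
\end{equation}
The eigenvalue equation says $\Delta_C\psi=(E-\nu)(E+\nu+n-1)\psi$. With
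$\Delta_CE=(E+2)\Delta_C$ this yields
\begin{align*}
\Delta_C\psi_+&=(E-\nu)(E+\nu+n+1)\psi_+,\\
\Delta_C\psi_-&=(E-\nu+2)(E+\nu+n-1)\psi_-,
\end{align*}
which are the first two identities. Bochner's formula and
$d(E\psi)=(\nabla_E+1)d\psi$ give $dL_0=(\vL+n)d$, and hence the third.

Every exponent of $r$ occurring in $\cP$ is $0$ or at least $1$. So
elements of $\cP$ and their differentials are bounded, and their Hessians
are $O(r^{-1})$. Since $r^{-2}$ is integrable on $B$, Lemma
\ref{heat}(i) shows that \eqref{eigen} holds for the self-adjoint
operators.

\smallskip\noindent
\textbf{Step 2: the identities on $\cP$.} Define $S:\cP\to\cP$ and a
bounded operator $G$ on $L^2(M)$ by $S1=0$, $G1=0$ and, on the remaining
basis elements,
$$
S\psi_{ij}=\frac{\Gamma(\nu+a)}{\Gamma(\nu+s)}\psi_{ij},\qquad
G\phi_i=\frac{\Gamma(\ell_i+a)}{\Gamma(\ell_i+s)}\phi_i .
$$
Write $[F]$ for the mean of $F|_M$ over $M$. We claim that, for $F\in\cP$,
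\begin{equation}\label{three}
\begin{gathered}
(SF)|_M=G(F|_M),\qquad dSF=\vR\,dF,\\
(E+a)SF+[F]/q=R\,(E+s)F .
\end{gathered}
\end{equation}
For $F=1$ these follow from $\mathfrak r(0)=1/(sq)$. Let $F=\psi$ be as
in Step 1, so that $[F]=0$. The first identity follows from the boundary
values found there, and the second from \eqref{eigen}. For the third,
$a+s=n$ gives
\begin{align*}
(2\nu+n-1)(E+s)\psi&=(\nu+s)\psi_++(\nu+a-1)\psi_-,\\
(2\nu+n-1)(E+a)\psi&=(\nu+a)\psi_++(\nu+s-1)\psi_- .
\end{align*}
By \eqref{eigen}, $R$ multiplies $\psi_+$ by
$\Gamma(\nu+a+1)/\Gamma(\nu+s+1)$. It multiplies $\psi_-$, when this is
non-zero, by $\Gamma(\nu+a-1)/\Gamma(\nu+s-1)$. So $R$ takes the first
line to $\Gamma(\nu+a)/\Gamma(\nu+s)$ times the second, as required.

\smallskip\noindent
\textbf{Step 3: approximation.} Let $H$ be the closure of $\cP$ in the
Sobolev space $H^1(B)$. It contains every Lipschitz function on
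$\overline B$. To see this, cut off near the vertex, which is possible as
$n+1>2$, and smooth the result up to $r=1$. Expansion in the $\phi_i$
then reduces us to functions $r^{\ell_i}b(r^2)\phi_i$ with
$b\in C^\infty[0,1]$. Finally approximate $b$ by polynomials in
$C^1[0,1]$.

The trace $H\to L^2(M)$ is bounded, and integration along rays gives
$$
\|\psi\|_{L^2(B)}\le C\big(\|\psi|_M\|_{L^2(M)}+\|d\psi\|_{L^2(B)}\big).
$$
The first two identities in \eqref{three} therefore show that $S$ extends
to a bounded operator on $H$. All three identities persist on $H$.

For the given $u$ and $F$, put $U=SF+[u]$. By \eqref{Pgamma} we have
$G(F|_M)=u-[u]$ and $[F]=q(a[u]+1)$. So $U$ has trace $u$ and satisfies
\eqref{key}. Since $dU=\vR\,dF$ is bounded, $U$ is locally Lipschitz up
to $r=1$.
\end{proof}

\noindent\textbf{Remark.} For an integer $\gamma=k$ we have
$R^{-1}=\prod_{j=1}^k(L+c_j+n)$. This is the product \eqref{product} in
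dimension $n+2$. Its factors are all positive when $k<n/2+1$, although
the last factor of $P_k$ itself ceases to be positive at $k=n/2$.

\begin{proof}[Proof of Theorem \ref{contraction}]
If $w$ is constant then so is $v$, since $P_\gamma$ has positive
eigenvalues on the $\phi_i$ with $i\ge1$. Otherwise choose
$\beta\in(0,1)$ with $\kappa(\beta)=K(w)$. Let $W$ be the extension from
Lemma \ref{extend}, and put
$$
F=W^{-s},\qquad \omega=dF,\qquad m=(E+s)F=sW^{-s-1}(W-EW).
$$
Then $m$ is bounded and $|\omega|\le\beta m$. Also $\bar m>0$, because
$F$ is not constant. By Lemma \ref{heat}(ii),
\begin{equation}\label{flow}
|e^{-t\vL}\omega|\le\beta\,e^{-tL}m\qquad(t>0).
\end{equation}
Let $U$ be the extension of $\Lambda(v)$ from Proposition
\ref{intertwine}. Integrating \eqref{flow} against $\mu$ gives
$$
|dU|\le\beta\,Rm=\beta\big((E+a)U+1\big).
$$
By Lemma \ref{restrict}, $K(v)\le K(w)$.

Now let $t\to\infty$ in \eqref{flow}. This gives
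$|\bar\omega|\le\beta\bar m$, where both sides are constants. Suppose the
inequality is strict. By Lemma \ref{heat}(iii) there are $\delta,T>0$
such that the two sides of \eqref{flow} differ by at least $\delta$,
almost everywhere, for all $t\ge T$. Hence
$$
|dU|\le\beta\,Rm-\delta\int_T^\infty\mu(t)\,dt .
$$
Since $Rm$ is bounded, $|dU|\le\beta'Rm$ for some $\beta'\in(0,\beta)$.
Lemma \ref{restrict} then gives $K(v)<K(w)$.

So $K(v)=K(w)$ forces $|\bar\omega|=\beta\bar m>0$. The unit parallel
form $e=\bar\omega/|\bar\omega|$ lies in $\ker\vL$, and therefore
$$
\int_B\langle\omega,e\rangle=\int_B\langle\bar\omega,e\rangle
=\beta\int_Bm .
$$
With $|\omega|\le\beta m$ this implies $\omega=\beta m\,e$ almost
everywhere. Put $\zeta=e(E)$. Then $|\zeta|\le1$, and $d\zeta=e$ since
$\nabla E=\mathrm{Id}$. Thus
$$
dW=-\beta(W-EW)\,d\zeta .
$$
Evaluating on $E$ gives $W=(W-EW)(1-\beta\zeta)$. Hence
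$d\log W=d\log(1-\beta\zeta)$, and $W$ is a constant multiple of
$1-\beta\zeta$.

As $E\zeta=\zeta$, we have $\zeta=r\phi$ for a function $\phi$ on $M$,
which is non-constant because $w$ is. The equation $\nabla d\zeta=0$
gives $\nabla^2\phi=-\phi g$ on $M$. By Obata's theorem \cite{Ob62}, a
closed manifold with such a function is the unit sphere, and then $\phi$
is linear.
\end{proof}

\begin{proof}[Proof of Corollary \ref{liouville}]
The function $v=u^{-1/a}$ satisfies \eqref{vw} with $w=a^{1/s}v^\sigma$,
where $\sigma=ap/s\in(0,1]$. Since $\sinh(\sigma t)\le\sigma\sinh t$ for
$t\ge0$, we get $K(v)\le K(w)\le\sigma K(v)$. If $\sigma<1$ then
$K(v)=0$. If $\sigma=1$ the equality case of Theorem \ref{contraction}
applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Einstein metrics have constant $Q_k$ by \eqref{product}. Conversely,
suppose $\hg=v^{-2}g$ has $Q_k^{\hg}$ equal to a constant $\widehat Q$.
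Scale $g$ so that $\lambda$ is $0$ or $1$. Integrating \eqref{law} gives
\begin{equation}\label{sign}
\widehat Q\int_Mv^{-s}=Q_k^g\int_Mv^{-a}.
\end{equation}
If $\lambda=0$, then $\widehat Q=0$ and $\Delta^k\Lambda(v)=0$, so $v$ is
constant.

Let $\lambda=1$ and $k<n/2+1$. Then $Q^g_k=q>0$, so $\widehat Q>0$ and
\eqref{vw} holds with $w=\widehat Q^{-1/s}v$. Thus $K(v)=K(w)$. By
Theorem \ref{contraction}, either $v$ is constant, or $M$ is the unit
sphere and $v$ is affine.

Let $\lambda=1$ and $k=n/2+1$. Then $a=-1$ and $Q_k^g=0$, so
$\widehat Q=0$ and $P_kv=0$. In \eqref{product} we have $c_k=-n$ and
$c_{k-1}=0$, and the other $c_j$ are positive. So $v$ is a constant plus
a function $\phi$ with $-\Delta\phi=n\phi$. The integrated Bochner
formula gives $\nabla^2\phi=-\phi g$, and \cite{Ob62} leads to the same
alternative as before.

In every case the Hessian of $v$ is pure trace. As $g$ is Einstein, this
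is the condition for $v^{-2}g$ to be Einstein.
\end{proof}

\section{Higher orders and negative scalar curvature}\label{beyond}

We now examine the two restrictions in Theorem \ref{main}. In this
section $\gamma=k$ and integrals are normalised to have total mass one.

We use a standard reduction. Let $J$ be a smooth function on an open set
in a sum $X\oplus Y$ of Hilbert spaces. Suppose that, for each $x\in X$,
the function $J(x,\cdot)$ has a unique critical point $y(x)$, and that
its Hessian there is invertible. By the implicit function theorem,
$J_0(x)=J(x,y(x))$ is smooth, and its critical points give critical
points of $J$.

\begin{proposition}\label{high}
There is a closed Einstein $n$-manifold of positive scalar curvature with
a non-Einstein conformal metric of constant $Q_k$ in each of the
following cases:
\begin{enumerate}
\item[(i)] $n\ge4$ is even and $k\ge n/2+2$;
\item[(ii)] $n$ is odd and sufficiently large, and $k=(n+3)/2$.
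\end{enumerate}
\end{proposition}

\begin{proof}
(i) On $S^n$ the operator $P_k$ annihilates the spherical harmonics of
degree at most $k-n/2$. Take $v^{-a}=1+\epsilon\phi$, with $\phi\ne0$ of
degree two and $\epsilon>0$ small. Then $v^{-2}g$ has $Q_k=0$. The
function $v$ is even and non-constant, so it is not affine, and the
metric is not Einstein.

(ii) Take the Einstein product $S^3\times S^{n-3}$ with $\lambda=1$. Here
$a=-3/2$, $s=n+3/2$ and $P_k1=\Gamma(s)/\Gamma(a)>0$. Let $A$ be
$P_k/(P_k1)$ acting on functions on $S^3$. By \eqref{law}, with
$u=v^{-a}$, it suffices to find a non-constant positive solution of
$$
Au=u^{-(2n+3)/3}.
$$
The resulting metric is not Einstein, by Theorem \ref{main}.

The non-zero eigenvalues of $-\Delta$ on this $S^3$ are
$\frac32(n-1),\,4(n-1),\dots$. The first corresponds to
$\ell=\frac32-\epsilon$ with $\epsilon=\ell^2/(n-1)\sim9/(4n)$. The
others have $\ell>\frac32$. So $A$ is positive except on the space
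$X\cong\R^4$ of first spherical harmonics, where it equals $-\alpha$ with
$$
\alpha=-\frac{\Gamma(\ell+s)\,\Gamma(-3/2)}{\Gamma(s)\,\Gamma(-\epsilon)}
\sim3\sqrt{\pi n}.
$$
For large $n$ we therefore have $16<\alpha<(2n+3)/3$.

On the positive functions in $H^k(S^3)=X\oplus Y$, where $Y=X^\perp$,
consider
$$
J(u)=\int\Big(\frac12uAu+\frac3{2n}u^{-2n/3}\Big).
$$
In the $Y$ variable it is coercive and uniformly convex. A non-negative
$C^1$ function with a zero has $\int u^{-2n/3}=\infty$, and $H^k$ embeds
compactly in $C^1$. So by Fatou's lemma the minimum over $Y$ is attained
at a positive function, and the reduction applies. By symmetry $J_0$ is a
radial function on $X$.

The function $u=1$ is critical for $J$, with positive definite Hessian
$A+(2n+3)/3$. Hence $J_0$ has a strict local minimum at $0$. If $x_1$ is
a coordinate function of the unit $3$-sphere, then as $t\to\infty$
$$
J_0(tx_1)\le J\big(t(2+x_1)\big)=\tfrac12t^2(4-\alpha/4)+o(1)\to-\infty .
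$$
So $J_0$ attains its maximum at a non-zero point. This gives a
non-constant solution, which is smooth by elliptic regularity.
\end{proof}

For negative scalar curvature the answer depends on the order.

\begin{proposition}\label{negative}
\begin{enumerate}
\item[(i)] Let $(M,g)$ be a closed Einstein $n$-manifold of negative
scalar curvature, and let $k<n/2$ be odd. Every conformal metric with
constant $Q_k$ is a constant multiple of $g$.
\item[(ii)] In every even dimension $n\ge4$ there is a closed Einstein
manifold of negative scalar curvature with a non-Einstein conformal
metric of constant $Q_{n/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\lambda=-1$, so that $P_k=\mathfrak p(-\Delta)$ with
$\mathfrak p(z)=\prod_j(z-c_j)$. The largest root is the simple root
$c_1=n(n-2)/4$. Put $h=(n-1)/2$. For $z=h^2-y^2$ we have
$$
|\mathfrak p(z)|=\Pi(y):=\prod_{j=1}^k\big|y^2-(j-\tfrac12)^2\big| .
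$$
We first show that
\begin{equation}\label{Pi}
\Pi(y)\le\Pi(k)\qquad(0\le y\le k).
\end{equation}
The function $\Pi$ increases for $y\ge k-\frac12$. For $y\ge0$, the
identity $|y-k+\frac12|\,\Pi(y+1)=(y+k+\frac12)\Pi(y)$ gives
$\Pi(y)\le\Pi(y+1)$. So we may assume $k-\frac32\le y\le k-\frac12$.
There the two linear factors vanishing at the endpoints have product at
most $\frac14$ in modulus, compared with $\frac34$ at $y=k$. Every other
linear factor is larger at $k$. This proves \eqref{Pi}.

(i) Here $h\ge k$ and $\mathfrak p(0)=-c$, where $c=\Pi(h)>0$. By
\eqref{Pi} and monotonicity, $\mathfrak p(z)\ge-c$ for all $z\ge0$. By
\eqref{sign} the constant $Q_k^{\hg}$ is negative. After rescaling $\hg$,
the function $u=v^{-a}$ satisfies $P_ku=-cu^p$ with $p=s/a>1$. Then
$$
0\le\int(u-1)(P_k+c)(u-1)=c\int(u-1)(u-u^p).
$$
The last integrand is negative wherever $u\ne1$, so $u=1$.

(ii) Let $k=n/2$ and $M=\Sigma^2\times N^{n-2}$, where both factors are
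closed hyperbolic manifolds scaled to have $\Ric=-(n-1)g$.

On the connected Teichm\"uller space of genus two hyperbolic surfaces,
the $j$th Laplace eigenvalue is continuous, and for every $j$ its infimum
is at most $\frac14$ \cite[Section 8.1]{Bu}. So every number greater than
$\frac14$ is an eigenvalue of some such surface. Since $c_1>(n-1)/4$, we
can choose $\Sigma$ with an eigenvalue $z_0$ near $c_1$ such that
$$
\mathfrak p(z_0)<0\quad(k\text{ odd}),\qquad
0<\mathfrak p(z_0)<n!\quad(k\text{ even}).
$$

On the functions of mean zero in $H^k(\Sigma)$, a space which embeds
compactly in $C^0$, put
$$
J(u)=\frac12\int uP_ku-(-1)^k(n-1)!\,\Phi(u),\qquad
\Phi(u)=\frac1n\log\int e^{nu}.
$$
A critical point $u$ is smooth, and by \eqref{law} the metric $e^{2u}g$
has constant $Q_k$. If $u\ne0$ this metric is not Einstein, by (i) with
$k=1$. The Hessian of $\Phi$ is a positive multiple of a variance, so it
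is positive on non-zero functions of mean zero. Jensen's inequality gives
$\frac12\|u\|_1-C\le\Phi(u)\le\|u\|_\infty$. The origin is a critical
point of $J$, with Hessian $P_k-(-1)^kn!$.

Suppose $k$ is odd. Let $X\ne0$ be the finite dimensional negative
spectral subspace of $P_k$, and let $Y=X^\perp$. In the $Y$ variable $J$
is coercive with positive definite Hessian, so we reduce by minimising
over $Y$. Then $J_0(x)\le J(x,0)\to-\infty$ as $|x|\to\infty$. By
\eqref{Pi},
$$
P_k\ge-\Pi(k)=-\prod_{i=0}^{n-1}\big(i+\tfrac12\big)>-n!,
$$
so $0$ is a strict local minimum of $J_0$. Hence $J_0$ has a non-zero
maximum point.

Suppose $k$ is even. Let $X$ be the positive spectral subspace of $P_k$,
so that $Y=X^\perp$ is finite dimensional. In the $Y$ variable $-J$ is
coercive with positive definite Hessian, so we reduce by maximising over
$Y$. The function $J_0$ is weakly lower semicontinuous, being a supremum
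of such functions. It is coercive because $J_0(x)\ge J(x,0)$. So it
attains its minimum. Its Hessian at $0$ is $(P_k-n!)|_X$, which has the
negative eigenvalue $\mathfrak p(z_0)-n!$. Hence the minimum point is
non-zero.
\end{proof}

\noindent\textbf{Remark.} Thus Theorem \ref{main} determines the exact
range of orders for positive Einstein metrics in even dimensions. We have
not decided the case of negative Einstein metrics with even $k<n/2$. In
odd dimensions we have not classified the pairs $(n,k)$ with $k>n/2+1$
for which the conclusion fails.

\end{document}
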